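\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypotheses}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\fg{{\mathfrak g}}
\def\fb{{\mathfrak b}}
\def\ev{\operatorname{ev}}
\def\e{\varepsilon}

\begin{document}

\centerline{\bf\large Families of Rationally Connected Pfaffian Systems}

\tableofcontents
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

\subsection{Statement of results}

The ground field is $\C$. Let $\pi:X\to B$ be a surjective morphism from a smooth projective variety to a smooth projective curve, with connected fibers of dimension $n\geq1$, and let $K=\C(B)$.

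Graber, Harris and Starr [GHS] proved that $\pi$ has a section if its general fiber is rationally connected. De Jong and Starr [dJS] extended this to separably rationally connected fibers in any characteristic. It is now also known that finitely many jets of the section can be prescribed. This is due to Hassett and Tschinkel [HT] at smooth fibers. At arbitrary fibers it follows from the tight approximation theorem of Wu [W], which builds on Du, Guo and Xie [DGX]; an algebraic proof by Starr and Tian is announced in [CT]. These results solve polynomial equations over $K$. In this paper we extend both existence and weak approximation to differential equations.

A {\em Pfaffian system} on $X$ is a homomorphism $\omega:T_X\to Q$ to a vector bundle of some rank $q$. We allow $\omega$ to have poles along finitely many fibers. A map $h$ from a curve to $X$ is {\em integral} if $h^*\omega=0$. For a section $u(t)$ in local coordinates, this is a system of $q$ equations
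$$a(t,u)\,u'+c(t,u)=0 .$$
Rational connectedness of the fibers does not ensure a solution: the Riccati equation $u'+u^2=t$ has none in $\C(t)$. We will ask that the fibers be connected by {\em integral} rational curves.

Let $X^\circ\subset X$ be the open set where $\pi$ is smooth and $\omega$ is regular and maps the relative tangent bundle $T_\pi$ onto $Q$. For an integral map $h:C\to X^\circ$, linearizing the equation in the directions of the fibers gives a first order operator
$$D_h:h^*T_\pi\to h^*Q\otimes\Omega_C,\qquad D_h(\varphi v)=\varphi D_hv+\omega(v)\,d\varphi .$$
Let $w$ be the coordinate on $\P^1$.

\begin{defn}\label{free}
An integral map $f:\P^1\to X_b\cap X^\circ$ is {\em very free} if $f^*T_\pi$ is ample and the map
$$D_{f,\alpha}:H^0(f^*T_\pi(-0-\infty))\to H^0(f^*Q\otimes\Omega_{\P^1}),\qquad v\mapsto D_fv+\alpha\,\omega(v)\frac{dw}w,$$
is surjective for every real $\alpha$ with $|\alpha|\leq\frac12$. The general fiber of $\pi$ is {\em $\omega$-rationally connected} if the scheme of integral maps from $\P^1$ to the fibers of $X^\circ\to B$ has an irreducible component $W$ whose general member is very free.
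\end{defn}

Surjectivity for $\alpha=0$ says that $f$ is unobstructed as an integral curve through two fixed points. The values $\alpha=j/N$ occur in the deformation theory of the multiple covers $f(w^N)$. When $Q=0$ we recover the usual notions.

There is a simple sufficient condition. Put $\cD=\ker(\omega|_{T_\pi})$. The restriction of $D_f$ to $f^*\cD$ is $\cO$-linear, and there the term involving $\alpha$ vanishes. So $f$ is very free if
\begin{equation}\label{crit}
\mbox{$f^*T_\pi$ is ample and $f^*\cD\to f^*Q\otimes\Omega_{\P^1}$ is onto, with ample kernel.}
\end{equation}
This condition is Zariski open, so one such curve in one fiber is enough.

\begin{thm}\label{main}
Suppose that the general fiber of $\pi$ is $\omega$-rationally connected, and that at least one of the following holds:
\begin{enumerate}
\item[(a)] $Q$ has rank at most $1$;
\item[(b)] $Q$ is globally generated on the general fiber;
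\item[(c)] every fiber meets $X^\circ$.
\end{enumerate}
Then $\pi$ has an integral section.
\end{thm}

The case $Q=0$ is the theorem of [GHS], which we do not use in the proof. In (a) and (b) nothing is assumed about the bad fibers, and the equations may have irregular singularities there.

Theorem~\ref{main} comes from a local-global principle that holds for every $Q$. A {\em local solution} at $b\in B$ is an integral formal arc centered on $X_b$, not contained in $X_b$, with generic point in $X^\circ$. It may be ramified over $B$. We call it {\em nondegenerate} if its linearization is controllable; the precise rank condition is in Section~\ref{nd}.

\begin{thm}\label{localglobal}
If the general fiber of $\pi$ is $\omega$-rationally connected and there is a nondegenerate local solution at every point of $B$, then $\pi$ has an integral section.
\end{thm}

\begin{thm}\label{wa}
Suppose that the general fiber of $\pi$ is $\omega$-rationally connected, and that the map $\ev:W\to X\times_BX$, $f\mapsto(f(0),f(\infty))$, has irreducible general fiber. Suppose given at every $b\in B$ a nondegenerate local solution $\hat s_b$ which is a formal section. Then for every finite set $\Sigma\subset B$ and every $M$ there is an integral section that agrees with $\hat s_b$ to order $M$ for all $b\in\Sigma$.
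\end{thm}

For $Q=0$ a suitable $W$ exists by work of Koll\'ar and Szab\'o [KS], and Theorem~\ref{wa} is weak approximation at all places. Applied to flag varieties it gives the following.

\begin{cor}\label{opers}
Let $G$ be a connected semisimple group. Every connection on the trivial $G$-bundle over $\operatorname{Spec}K$ has an oper structure. This structure can be chosen to agree to any finite order with given oper structures on finitely many formal punctured discs.
\end{cor}

The local statement is a theorem of Frenkel and Zhu [FZ], which we use. Arinkin [A] proved that every connection over $K$ has a possibly degenerate oper structure, and hence that every irreducible one has an oper structure. For classical groups see also [BKS].

Two questions remain. We do not know whether the alternatives (a)--(c) can be dropped from Theorem~\ref{main}; by Theorem~\ref{localglobal} it would be enough to construct nondegenerate local solutions. Nor do we know whether the freeness in Definition~\ref{free} can be weakened to the existence of an integral rational curve through two general points of a fiber.

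\medskip

The proof starts from holomorphic solutions on the regions into which some circles divide $B$. Along a circle $|t|=1$ we choose very free curves $f_t$ joining the solutions on the two sides. For large $N$ the map $t\mapsto f_t(t^N)$ passes from one solution to the other and is nearly integral, and we correct it. Maps of this form are familiar from the Riemann--Hilbert method, used for Legendrian curves in [AFL]. Inserting many spheres to obtain a global holomorphic curve is the method of [Go] and [DGX]. Ramified local solutions force us to work on a cover of $B$, which we then degenerate to a union of copies of $B$, as in [GHS].

\section{Preliminary definitions and constructions}

The following assumptions are in force in Sections 2 and 3.

\begin{hyp}\label{hyp}
The general fiber of $\pi$ is $\omega$-rationally connected. We replace $W$ by a dense open subset on which every $f$ is very free and the splitting types of $f^*T_\pi$ and $f^*Q$ are constant.
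\end{hyp}

In the space of all maps from $\P^1$ to the fibers, $W$ is cut out by a section of the bundle with fibers $H^0(f^*Q\otimes\Omega)$, and the derivative of this section is $D_f$. Hence $\ev$ is smooth. By generic topological triviality [V], there is a dense Zariski open subset $\Theta$ of the main component of $X\times_BX$ over which $\ev$ is a fiber bundle. Its fibers are nonempty and have finitely many connected components.

Let $r=n-q$ be the rank of $\cD$. At a general point of $X$, the iterated brackets of sections of $\cD$ span $T_\pi$. If not, they define a foliation with leaves of dimension less than $n$ near $f(0)$, for general $f\in W$. For $p$ near $0$, and $g\in W$ near $f$ with $g(0)=f(0)$, the point $g(p)$ lies on the local leaf through $f(0)$. But reparametrization shows that $g\mapsto(g(0),g(p))$ is smooth at $f$ for all but finitely many $p$, a contradiction. We fix a proper closed subset $Z\subset X$ containing $X\setminus X^\circ$ and the points where the brackets fail to span.

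Locally on $X^\circ$ the bundle $\ker\omega$ has a frame $\xi_0,\dots,\xi_r$, in which $\xi_1,\dots,\xi_r$ span $\cD$ and $\xi_0$ lifts a vector field $\partial$ on $B$. The integral sections are the solutions of
\begin{equation}\label{control}
s'=\xi_0(s)+\textstyle\sum_jz_j\,\xi_j(s),
\end{equation}
where the {\em controls} $z_j$ are arbitrary functions. We fix a Zariski open set $X'\subset X\setminus Z$ which carries such a frame and maps with connected fibers onto a dense open set $U\subset B$.

Deformations of a map to $X$ will always keep its projection to $B$ fixed. We use the fact that a holomorphic section of a submersion over a Stein manifold has a neighborhood fiberwise biholomorphic to a neighborhood of zero in its normal bundle ([F], Section 3.3).

\subsection{Nondegenerate solutions}\label{nd}

Let $F$ be a differential field. Let $L:F^n\to F^q$ be a first order operator whose leading coefficient $a$ has rank $q$. We call $L$ {\em nondegenerate} if $F^n$ is the only subspace $V\supset\ker a$ with $LV\subset aV$. After a linear change of variables,
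$$L(x,y)=\partial_1y-a_2x,\qquad \partial_1=\partial-a_1 .$$
Nondegeneracy then says that the columns of $a_2,\partial_1a_2,\dots,\partial_1^{q-1}a_2$ span $F^q$. An integral map $s$, nonconstant over $B$, is nondegenerate if $D_s$ is. This property is preserved by ramified covers and by small perturbations, in either the uniform or the $t$-adic sense.

{\em A nondegenerate operator has a right inverse $R$ which is a differential operator} (compare [Gr], 2.3.8). Indeed, write $\eta=\sum_j(\partial_1^ja_2)c_j$ by Cramer's rule, and apply repeatedly the identity
$$(\partial_1^ja_2)c=\partial_1\big((\partial_1^{j-1}a_2)c\big)-(\partial_1^{j-1}a_2)c' .$$
The coefficients of $R$ are rational functions of those of $L$ and their derivatives. The same formula serves for every operator at which its denominator is nonzero.

The next lemma is a form of the principle that generic controls are nonsingular [S].

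\begin{lm}\label{generic}
Let $s$ be a local solution whose coordinates generate a differential field $F$ of differential transcendence degree at least $r$ over $\overline K$. Then the Zariski closure of $s$ in $X^\circ_{\overline K}$ is invariant under $\cD$. If $s$ is not contained in $Z$, it is nondegenerate.
\end{lm}

\begin{proof}
By (\ref{control}), $F$ is generated as a field by $\overline K(s)$ and the derivatives $z_j^{(l)}$. So the $z_j$ are differentially independent. Since $\overline K(s)$ has finite transcendence degree, there is an $l_0$ such that the $z_j^{(l)}$ with $l\geq l_0$ are algebraically independent over the field generated by $\overline K(s)$ and the remaining ones. This gives derivations $\partial_{j,l}=\partial/\partial z_j^{(l)}$ of $F$ over $\overline K(s)$ for $l\geq l_0$. The formula $\partial_{j,l}=[\partial_{j,l+1},\partial]$ then gives them for all $l\geq0$. For a regular function $h$, the derivation $[\partial_{j,0},\partial]$ sends $h(s)$ to $(\xi_jh)(s)$. So $\xi_j$ preserves the ideal of $s$.

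On the $F$-vector space $s^*T_\pi$ put
$$\nabla(c\otimes\zeta)=c'\otimes\zeta+c\otimes[\xi_0,\zeta]+\textstyle\sum_jcz_j\otimes[\xi_j,\zeta].$$
Then $D_sv$, evaluated on $\partial$, is $\omega(\nabla v)$. We must show that the smallest $\nabla$-stable subspace $V$ containing $\xi_1,\dots,\xi_r$ is the whole space. A basis of $V$ involves only finitely many $z_j^{(l)}$, so $V$ is stable under $\partial_{j,l}$ for large $l$. As $[\partial_{j,l+1},\nabla]=\partial_{j,l}$, it is stable under all of them. It is therefore stable under $[\partial_{j,0},\nabla]$, which sends $1\otimes\zeta$ to $1\otimes[\xi_j,\zeta]$. So $V$ contains all the iterated brackets.
\end{proof}

\begin{cor}\label{good}
If $X_b$ meets $X^\circ$, there is a nondegenerate holomorphic integral section of $X^\circ$ near $b$.
\end{cor}

\begin{proof}
Take differentially independent convergent series as controls. As the initial point varies, the solutions of (\ref{control}) fill an open set. One of them is not contained in $Z$.
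\end{proof}

\begin{lm}\label{converge}
A nondegenerate local solution agrees to any given order with a convergent nondegenerate one.
\end{lm}

\begin{proof}
Make a base change so that the solution becomes a formal section, and resolve the total space. Then blow up the closed point of the section repeatedly. After finitely many steps it has a chart $(t,u)$ whose part over $t\neq0$ lies in $X^\circ$ and carries a frame of $Q$. Clearing a power of $t$, we get the equation
$$\Phi(u)=a(t,u)u'+c(t,u)=0,$$
with $a$ and $c$ holomorphic and $a$ of rank $q$ for $t\neq0$. Let $\hat u$ be the formal solution.

The linearization at $u$ has a right inverse $R_u$. Its coefficients are quotients, with a common denominator $\Delta(u)$, of functions holomorphic in $(t,u)$ and polynomial in finitely many derivatives of $u$. Moreover $\Delta(\hat u)\neq0$. Let $u_0$ be the truncation of $\hat u$ in a large degree $k$, and put
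$$u_{j+1}=u_j-R_{u_j}\Phi(u_j).$$
Let $\e_j$ be the supremum of $|\Phi(u_j)|$ on the disc $|t|\leq\delta(1+2^{-j})$, so that $\e_0\leq C\delta^k$.

Suppose that $u_j$ is close to $u_0$ together with the relevant derivatives, that $\Delta(u_j)/\Delta(u_0)$ is close to $1$, and that $\Phi(u_j)$ vanishes to order $k$. By Cauchy's estimates there is a $\nu>\operatorname{ord}\Delta(\hat u)$, independent of $k$, with the following properties. On the next disc, the correction and its relevant derivatives vanish to order $k-\nu$ and are bounded by $C(2^j/\delta)^\nu\e_j$. Also
$$\e_{j+1}\leq C(2^j/\delta)^{2\nu}\e_j^2 .$$
Here $C$ is independent of $j$ and $\delta$. Take $k\geq4\nu$ and then $\delta$ small. By induction $\e_j\leq2^{-(2\nu+1)j}\e_0$, and the corrections have sum $O(\delta^{k-\nu})$. With the Schwarz lemma, this shows that the assumptions on $u_j$ persist. The limit is a solution on $|t|<\delta$ which agrees with $\hat u$ to order $k-\nu$.
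\end{proof}

A {\em piece} will mean a compact connected Riemann surface $P$ with nonempty boundary, together with a nondegenerate holomorphic integral map $s$ on a neighborhood of $P$. Each boundary circle is to be a level set of $|t|$ for a given holomorphic coordinate $t$. We allow two kinds. Either $s(P)\subset X^\circ$, or $P$ is a disc and $s$ lies in a chart as in the last proof, possibly after a further base change. In the second case we call $t=0$ the {\em center}.

Let $\cF(P)$ be the Banach space of holomorphic forms on the interior of $P$ whose Laurent series converge absolutely on the boundary circles. Let $\cE(P)$ be the Banach algebra of functions with differential in $\cF(P)$. In both spaces the elements holomorphic near $P$ are dense.

Vector bundles near $P$ are trivial. So deformations of $s$ are described by small $u\in\cE(P)^n$, and the equation is a holomorphic map $\Phi$ to $\cF(P)^q$, with $\Phi(0)=0$ and $d\Phi(0)=D_s$. We split $u=(x,y)$ so that the $r$ coordinates $x$ span the kernel of the leading coefficient of $D_s$. If $P$ has a center, we require $u$ to vanish there to a fixed large order $M$.

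\begin{lm}\label{piece}
Let $P$ be a piece.
\begin{enumerate}
\item Let $\Lambda\subset P$ be a finite set containing the center, if any. There is a $\nu$ such that, for all $k$, every $\eta$ holomorphic near $P$ and vanishing to order $k+\nu$ on $\Lambda$ equals $D_sv$, with $v$ holomorphic near $P$ and vanishing to order $k$ on $\Lambda$.
\item The solutions near $s$ form a Banach manifold $S(P)$ with tangent space $T(P)=\ker D_s$. Evaluation at a point other than the center is a submersion to the fiber.
\item Let $O_i\subset P$ be small closed collars of the boundary circles. Let $A_i\supset O_i$ be closed annuli which extend them outward, within the domain of $s$, with $A_i\cap P=O_i$. Then
$$T(P)\oplus\textstyle\bigoplus_iT(A_i)\to\bigoplus_iT(O_i)$$
is surjective.
\end{enumerate}
\end{lm}

\begin{proof}
(1) At a pole of $R$ outside $\Lambda$, the equation $D_sv=\eta$ is nonsingular and has a local solution. Choose $v_1$ which agrees with these solutions to high order and vanishes to high order on $\Lambda$. Take $v=v_1+R(\eta-D_sv_1)$.

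(2) In the variables $y$, the operator $D_s$ is $d$ followed by a matrix invertible away from the center, plus a compact operator. So it is Fredholm in $y$. Hence $D_s$ has closed image and a bounded right inverse on that image. If there is no center, (1) shows that $D_s$ is surjective. If there is a center, (1) shows that the image contains all forms vanishing to order $M+\nu$. The nonlinear part of $\Phi$ vanishes to order $2M-1$, so for $M>\nu$ the map $\Phi$ takes values in the image of $D_s$. In both cases the implicit function theorem applies.

To realize a given vector at a point $p$, take a local solution of $D_sv=0$ with that value. Approximate it to high order by a function on $P$ that vanishes to high order at the center. Then correct this function by (1), with $p\in\Lambda$.

(3) The map $\cE(P)\oplus\bigoplus\cE(A_i)\to\bigoplus\cE(O_i)$ is surjective, by Laurent decomposition and the solution of Cousin's problem near $P\cup\bigcup A_i$. By the Fredholm property, the $x$-components of elements of $T(P)$ form a closed subspace of finite codimension in $\cE(P)^r$. So this subspace and the $\cE(A_i)^r$ have closed image in $\bigoplus\cE(O_i)^r$. The image contains the Laurent polynomials, and is therefore everything. Thus, after subtracting an element of $T(P)$, a given solution $(x,y)$ on $\bigcup O_i$ has $x$ extending to $\bigcup A_i$. Then $y$ extends too, because it solves a nonsingular linear differential equation.
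\end{proof}

\subsection{The first construction}

The first construction gives a solution near a graph.

\begin{lm}\label{graph}
Let $\Gamma\subset U$ be a connected finite graph with smooth edges. There is a nondegenerate holomorphic integral section of $X'$ on a neighborhood of $\Gamma$.
\end{lm}

\begin{proof}
Any two points in a fiber of $X'$ are joined by a concatenation of flows of the $\xi_j$, $j\geq1$, in such a way that the endpoint is a submersive function of the flow times. This is the Chow--Rashevskii theorem in the form given by its usual proof ([M], Chapter 2).

Choose a point of $X'$ over each vertex. Cover an edge by finitely many intervals carrying trajectories of $\xi_0$, the first and last of which pass through the chosen points. To switch from one trajectory to the next, use the controls of a concatenation as above, smoothed and compressed into a short subinterval. After time is rescaled, the contribution of $\xi_0$ tends to zero with the length of this subinterval. So the flow times can be adjusted to land exactly on the next trajectory. We make at least one switch on each edge.

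This gives continuous controls on $\Gamma$ for which (\ref{control}) has a solution with the chosen values at the vertices. They lie in a finite-dimensional affine space of controls on which the terminal values along the edges vary submersively. Continuous functions on $\Gamma$ are uniform limits of functions holomorphic near $\Gamma$, by the Mergelyan--Bishop theorem. Approximate this affine space and use the implicit function theorem. We obtain holomorphic controls with the same two properties. The resulting solution is holomorphic and single valued near $\Gamma$.

If it were degenerate, there would be a proper $\nabla$-stable subbundle $V\supset\cD$ along it. The variation $v$ caused by a change $\dot z_j$ of the controls satisfies $\nabla v=\sum\dot z_j\xi_j$. Starting from zero it would stay in $V$, contrary to submersivity.
\end{proof}

\subsection{The second construction}

The second construction passes from one solution to another across a circle. Fix $0<\rho<\rho'<1$ and put
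$$A=\{\rho\leq|t|\leq\rho^{-1}\},\quad O_-=\{\rho\leq|t|\leq\rho'\},\quad O_+=\{t:t^{-1}\in O_-\}.$$

\begin{lm}\label{wall}
Let $t\mapsto f_t$ be a holomorphic map from a neighborhood of $A$ to $W$, such that $s_-(t)=f_t(0)$ and $s_+(t)=f_t(\infty)$ are integral and nondegenerate. Let $T_\pm$ be the space $T(A)$ for $s_\pm$. For large $N$ there is a family of integral maps on $A$, with the same projection to $B$ as $s_\pm$, parametrized by a ball in $T_-\oplus T_+$ that is independent of $N$.

Restriction to $O_\pm$ gives holomorphic maps from this ball to $S(O_-)\times S(O_+)$, bounded uniformly in $N$. As $N\to\infty$, their values at $0$ tend to $(s_-,s_+)$, and their differentials at $0$ tend in norm to $(v_-,v_+)\mapsto(v_-|_{O_-},v_+|_{O_+})$.
\end{lm}

\begin{proof}
We perturb the map $t\mapsto f_t(t^N)$. Constants $C$ are independent of $N$.

\medskip\noindent\underline{Stage 1: norms.} Put
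$$\beta(m)=\begin{cases}1+m/N,&m\geq0,\\(1+|m|)\rho^m,&m<0,\end{cases}\qquad\gamma(m)=\frac{\beta(m)}{1+|m|}.$$
Separating cases according to signs gives
$$\beta(m+m')\leq\beta(m)\beta(m'),\qquad\gamma(m+m')\leq\gamma(m)\beta(m').$$
Also $1/N\leq\gamma(m)\leq\max(1,\rho^m)$ for all $m$, and $\gamma(m)\leq3/N$ for $m\geq N/2$.

On $\rho\leq|t|\leq1$, let $E_-$ be the space of functions $\sum u_mt^m$ with norm $\sum\beta(m)|u_m|$. Let $F_-$ be the space of forms $\sum\eta_mt^m\,dt/t$ with norm $\sum\gamma(m)|\eta_m|$. Define $E_+$ and $F_+$ in the same way using $1/t$. On the unit circle define $E_0$ and $F_0$ with the weights $1+|m|/N$ and $1/N$. Each $E$ is a Banach algebra, and the corresponding $F$ is a Banach module over it. The maps $d:E\to F$ and the restrictions to the circle have norm at most $1$.

We write $O(1)$ for a function of $(t,w)$ that is holomorphic and bounded, independently of $N$, on a fixed neighborhood of $A\times\{|w|\leq1\}$. After the substitution $w=t^N$ it has bounded norm in $E_-$, since $\beta(m+lN)\leq(1+l)\beta(m)$. The forms $dt$ and $dw$ have bounded norm in $F_-$. We use the same conventions on the plus side, with $1/w$ in place of $w$.

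\medskip\noindent\underline{Stage 2: the equation.} The splitting types are constant and $A$ has Stein neighborhoods. So near $A\times\P^1$ we have
$$f^*T_\pi=\textstyle\bigoplus\cO(k_i),\qquad f^*Q=\bigoplus\cO(l_j),\qquad k_i,l_j\geq1 .$$
Let $e_i$ and $\e_j$ be the standard frames for $w\neq\infty$. For $w\neq0$ we use $w^{k_i}e_i$ and $w^{l_j}\e_j$.

Choose fiberwise charts $\Psi_\mp(t,w,u)$ around $f_t(w)$, for $|w|\leq1$ and $|w|\geq1$ respectively, whose derivatives in $u$ at $u=0$ are these frames of $f^*T_\pi$. Extend the frames of $f^*Q$ over the charts. Near $|w|=1$ the change of chart is $u_-=\operatorname{diag}(w^{k_i})u_++O(|u_+|^2)$, and the change of frame is $\operatorname{diag}(w^{l_j})+O(|u_+|)$.

Set $w=t^N$. A small pair $(u_-,u_+)\in E_-^n\oplus E_+^n$ that matches on the unit circle defines a map on $A$, holomorphic in the interior. The matching condition is a uniformly bounded holomorphic map to $E_0^n$. Its differential at $0$ has a uniformly bounded right inverse: assign the modes $m\geq0$ to $u_-$ and the others to $u_+$. So the matching pairs are parametrized, with uniform bounds, by a ball of fixed radius in the kernel $H$ of this differential. The space $H$ is a weighted $\ell^1$-space, with basis $t^me_i$ and weights $\beta(m)+\beta(k_iN-m)$.

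The pullback of $\omega$ by such a map is a pair $(\eta_-,\eta_+)\in F_-^q\oplus F_+^q$. It lies in the kernel of a linear matching map $J_u$ to $F_0^q$, and $\|J_u-J_0\|\leq C\|u\|$. The map $J_0$ has a uniformly bounded right inverse: in the $j$th component, assign the modes $m\geq l_jN/2$ to the minus side and the others to the plus side. Let $\Pi$ be the resulting projection onto $H'=\ker J_0$. It is injective on $\ker J_u$ for all $u$ in a ball of fixed radius. So our map is integral if and only if
$$\Phi_N(u):=\Pi(\eta_-,\eta_+)=0 .$$
The maps $\Phi_N$, from a ball of fixed radius in $H$ to $H'$, are holomorphic and uniformly bounded. The space $H'$ is a weighted $\ell^1$-space, with basis $\eta_{j,m}=t^m\e_j\,dt/t$ and weights $\gamma(m)+\gamma(l_jN-m)$.

Write $\Psi_-^*\omega=a\,du+g\,dw+c\,dt$. Since $f_t$ and $s_-$ are integral, we have $g(t,w,0)=0$ and $c(t,0,0)=0$. So at $u=0$ we get $\eta_-=w\,O(1)\,dt$, and similarly for $\eta_+$. Thus
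\begin{equation}\label{error}
\|\Phi_N(0)\|\leq C/N .
\end{equation}
We have $d\Phi_N(0)=\Pi\ell$, where on the minus side
$$\ell v=a\,dv+(g_uv)\,dw+(c_uv)\,dt,$$
with coefficients taken at $(t,t^N,0)$. There is a similar formula on the plus side. In the same notation, $D_{f_t}V=(a\,\partial_wV+g_uV)\,dw$, and $D_{s_-}v=a\,dv+(c_uv)\,dt$ with coefficients taken at $w=0$.

\medskip\noindent\underline{Stage 3: two estimates.}

(i) {\em Let $\theta$ be a bounded holomorphic section of $f^*Q\otimes\Omega_{\P^1}$ near $A\times\P^1$, and let $|\mu|\leq N/2$ be an integer. Then there is a $v\in H$ with}
$$\|v\|\leq C,\qquad\|\ell v-t^\mu\theta\|\leq C/N .$$

Put $\alpha=\mu/N$, and solve $D_{f_t,\alpha}V=\theta$ with $V$ holomorphic in $t$ and vanishing at $w=0,\infty$. This can be done linearly in $\theta$ and with uniform bounds, because surjections of bundles split over a Stein base and $\alpha$ lies in a compact interval. Let $v=t^\mu V(t,t^N)$. Since $\mu\,dt/t=\alpha\,dw/w$, on the minus side
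$$\ell v-t^\mu\theta=t^\mu(a\,\partial_tV+c_uV)\,dt=t^{\mu+N}O(1)\,dt .$$
This has norm at most $C\gamma(\mu+N)\leq C/N$. The plus side is the same. Note also that the norms of $v$ in $\cE(O_\pm)$ tend to zero uniformly in $\mu$.

\smallskip

(ii) {\em Let $m\leq N/2$ and $v=t^mh(t)$, with $h=O(1)$. Regard $v$ as an element of $H$, and $D_{s_-}v$ as an element of $H'$, by means of the frames $e_i$ and $\e_j$. Then there is a $\hat v\in H$, linear in $h$, with}
$$\|\hat v\|\leq C\beta(m),\qquad\|\ell\hat v-D_{s_-}v\|\leq C\beta(m)/N .$$
{\em The norms of $\hat v-v$ in $\cE(O_-)$ and of $\hat v$ in $\cE(O_+)$ tend to zero uniformly in $m$.}

View $h$ as a section of $f^*T_\pi$ vanishing at $w=\infty$, and put $a_0=a(t,0,0)$. The section $\omega(h)-a_0h$ of $f^*Q$ vanishes at $0$ and $\infty$. Therefore
$$\theta=D_{f_t}h+\frac mN\big(\omega(h)-a_0h\big)\frac{dw}w$$
is regular on $\P^1$. On the two sides we have
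$$\ell v-D_{s_-}v=t^m\theta+t^mw^{\pm1}O(1)\,dt,$$
the exponent $+1$ being on the minus side. If $|m|\leq N/2$, the last term has norm $O(1/N)$, and we obtain $\hat v$ by subtracting from $v$ the element given by (i). If $m<-N/2$, the whole right hand side has norm at most
$$C(N+|m|)\max(1,\rho^{m+N})\leq C\rho^{N/2}\beta(m),$$
and we take $\hat v=v$. Finally, in the plus chart the components of $v$ are $t^{m-k_iN}O(1)$, with $m-k_iN\leq-N/2$. This gives the remaining assertions. By symmetry, (ii) has a counterpart for $s_+$.

\medskip\noindent\underline{Stage 4: solving the equation.} We define an approximate right inverse of $\ell$ on the basis $\eta=\eta_{j,m}$. Fix a large integer $m_0$.

If $N/2<m<(l_j-\frac12)N$, write $m=kN+\mu$ with $1\leq k<l_j$ and $|\mu|\leq N/2$. Then $\eta=N^{-1}t^\mu\theta$, where $\theta=w^k\e_j\,dw/w$, and (i) applies. The relative error is $O(1/N)$, because $\|\eta\|\geq1/N$.

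If $m\leq N/2$ and $|m|>m_0$, apply (ii) to $m^{-1}t^mh$, where $a_0h=\e_j$. Here $D_{s_-}(m^{-1}t^mh)=\eta+m^{-1}t^mO(1)\,dt$. The resulting element has norm at most $C\gamma(m)\leq C\|\eta\|$, and the relative error is at most $C/m_0+C/N$.

If $|m|\leq m_0$, solve $D_{s_-}h=\eta$ near $A$ by Lemma~\ref{piece}(1), and apply (ii) with exponent $0$. Only finitely many $h$ occur, and they do not depend on $N$. The relative error is at most $C(m_0)/N$.

The modes $m\geq(l_j-\frac12)N$ are treated in the same way using $s_+$.

Choose $m_0$ and then $N$ large. Since $H'$ is an $\ell^1$-space, we have constructed a uniformly bounded operator whose composite with $d\Phi_N(0)$ is within $\frac12$ of the identity. So $d\Phi_N(0)$ has a uniformly bounded right inverse $R_N$.

Next let $v=\sum v_mt^m\in T_-$. Its norm is comparable to $\sum(1+|m|)\rho^{-|m|}|v_m|$. Apply (ii) to each term with $m\leq N/2$, and call the sum $\iota v$. A term with $m>N/2$ contributes at most $C(1+m)\rho^{N/2-m}|v_m|$ to $D_{s_-}v$ in the norm of $H'$. As $D_{s_-}v=0$, it follows that $\|\ell\iota v\|\leq C\|v\|/N$. Treating $T_+$ likewise, we get a uniformly bounded map $\iota:T_-\oplus T_+\to H$. Its restriction to $O_\pm$ tends in norm to the restriction map in the statement.

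By (\ref{error}) and the implicit function theorem, the equation $\Phi_N(\iota v+R_Ny)=0$ has a holomorphic solution $y(v)$ on a ball of fixed radius. Both $y(0)$ and $dy(0)$ are $O(1/N)$. The restrictions $E_\pm\to\cE(O_\pm)$ are uniformly bounded, and $t^{\mp N}\to0$ in $\cE(O_\pm)$. The lemma follows.
\end{proof}

\begin{prop}\label{glue}
Let $C\to B$ be a finite map from a compact Riemann surface, and let $C$ be divided into pieces by finitely many disjoint circles. Suppose that along each circle the pair $(s_-,s_+)$ of solutions on its two sides lifts continuously to $W$. Then $C\to B$ lifts to an integral morphism $C\to X$. The lift may be chosen to agree with the given solutions to any finite order at the centers.
\end{prop}

\begin{proof}
Since $\ev$ is a submersion, we can approximate each lift to $W$ by a real analytic lift. This extends holomorphically to a thin annulus $A$, and Lemma~\ref{wall} applies. Shrink the pieces so that they overlap these annuli in the collars $O_\pm$.

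Consider the product of the manifolds $S(P)$ and the balls of Lemma~\ref{wall}. Map it to $\bigoplus T(O)$ by taking, on each collar $O$, the difference of the two restrictions in a fixed chart of $S(O)$. These maps are holomorphic and bounded uniformly in $N$ near the origin, and their values at the origin tend to $0$. Their differentials there converge to an operator that is surjective by Lemma~\ref{piece}(3). By the surjective mapping theorem they have zeros for large $N$. At a zero the local maps glue to a holomorphic integral map $C\to X$, which is algebraic because $C$ is compact.
\end{proof}

\section{Proof of the main theorem}

\subsection{From local to global solutions}

We will specialize solutions by means of the following lemma.

\begin{lm}\label{limit}
Let $C_\lambda\to B$ be an algebraic family of finite flat covers, and $\omega_\lambda$ an algebraic family of Pfaffian systems on $X$, over an irreducible variety $T$. Suppose that for all $\lambda$ in a nonempty analytic open set, $C_\lambda$ is smooth and has an $\omega_\lambda$-integral lift to $X$. If $C_{\lambda_0}$ is reduced, then its normalization has an $\omega_{\lambda_0}$-integral lift.
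\end{lm}

\begin{proof}
The integral lifts are parametrized by countably many varieties, so one of these dominates $T$. Hence there is a lift over the fraction field of a discrete valuation ring dominating $\cO_{T,\lambda_0}$. The family of curves over this ring is smooth at the generic points of its special fiber. The lift extends to those points because $X$ is proper, and the equation continues to hold there.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{localglobal} and~\ref{wa}]
Let $\Sigma\subset B$ be a finite set containing $B\setminus U$ and the points at which we wish to approximate. By Lemma~\ref{converge}, each point of $\Sigma$ has a small disc around it which, after a cyclic cover, carries a nondegenerate holomorphic solution. Complete these discs to a cell decomposition of $B$. By Corollary~\ref{good} we can take the other faces so small that each carries a nondegenerate integral section of $X^\circ$. Call the solutions on the faces $s_1,\dots,s_k$. Lemma~\ref{graph} gives a solution $s_0$ near the $1$-skeleton.

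On the $j$th open face choose a conformal coordinate $t$ onto a round disc, centered at a point $b_j$. If the face contains a point of $\Sigma$, we take that point as $b_j$. Scale $t$ so that $s_0$ is defined near the part of the face where $|t|\geq1$.

By Lemma~\ref{piece}(2), applied to slightly larger pieces, we can perturb the solutions so that each pair $(s_j,s_0)$ takes some value in $\Theta$. It then takes values in $\Theta$ outside a discrete set. After a small change of radii, it maps the whole circle $|t|=1$, or its cyclic cover, into $\Theta$. Pulling back $W$ gives a fiber bundle over this circle.

In Theorem~\ref{wa} no cyclic covers occur and these bundles have connected fibers. So they have sections, and Proposition~\ref{glue} with $C=B$ finishes the proof.

For Theorem~\ref{localglobal}, choose $m$ so divisible that each $s_j$ is a function of $t^{1/m}$ and each of the bundles has a section over the circle $|t^{1/m}|=1$. Choose a reduced divisor of degree $md$, with $d\geq k+g(B)$, which consists of $b_1,\dots,b_k$ and points outside the discs $|t|\leq1$. It is the divisor of a section $\lambda_1$ of $L^m$, for some line bundle $L$ of degree $d$. Consider the covers
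$$C_\lambda:\ z^m=\lambda,\qquad\lambda\in H^0\big(L^m(-b_1-\dots-b_k)\big).$$
For $\lambda$ near $\lambda_1$ the curve $C_\lambda$ is smooth, and over each disc it is the cover given by $t^{1/m}$. Proposition~\ref{glue}, applied to the pullbacks of $s_0,\dots,s_k$, gives an integral lift of $C_\lambda$.

By Riemann--Roch, $L(-b_1-\dots-b_k)$ has a nonzero section $h$. The curve $C_{h^m}$ is a reduced union of $m$ copies of $B$. Lemma~\ref{limit} now gives an integral section.
\end{proof}

With Corollary~\ref{good}, this proves case (c) of Theorem~\ref{main}. It also proves the case $q=0$, in which every arc that is nonconstant over $B$ is a nondegenerate local solution.

\subsection{The case of one equation}

The following lemma is an application of the Camacho--Sad index theorem [CS]. We argue as in Toma's proof [T] of the separatrix theorem. The facts about foliations that we use are in [Br], Chapters 1--3.

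\begin{lm}\label{separatrix}
Let $\Delta$ be a disc, and let $\cG$ be a singular holomorphic foliation on $\Delta\times\P^1$ different from the fibration over $\Delta$. Then $\cG$ has an invariant formal arc centered on the fiber over $0$ and not contained in it.
\end{lm}

\begin{proof}
By Seidenberg's theorem we can blow up until the singularities on the fiber are reduced. The fiber $F=\sum m_iC_i$ is then a normal crossing tree of rational curves. Suppose that there is no such arc. Then every $C_i$ is invariant. A reduced singularity has two transverse formal separatrices, so the only singularities on $F$ are its nodes.

The index theorem says that $C_i^2$ is the sum of the indices along $C_i$. At a nondegenerate node the two indices satisfy $\lambda_{ij}\lambda_{ji}=1$. At a saddle-node one branch, the strong one, has index $0$.

Suppose that there are $k>0$ saddle-nodes. Cutting the tree at them leaves $k+1$ subtrees, so some subtree $F'$ contains only strong branches. Since $F'$ is a tree, we can assign nonzero complex numbers $\mu_i$ to its components so that $\mu_j/\mu_i=-\lambda_{ij}$ at each of its nodes. Then $\sum\mu_iC_i$ is orthogonal to every component of $F'$. This is impossible, because the intersection form on a proper part of a fiber is negative definite.

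So all nodes are nondegenerate. If $n_i$ is the number of nodes on $C_i$, then
$$T_\cG\cdot C_i=2-n_i=-(K_S+F_{\rm red})\cdot C_i,$$
where $K_S$ is the canonical class of the surface. Hence $T_\cG\cdot F=2$. But on a general fiber $T_\cG$ has a nonzero map to the trivial normal bundle, so $T_\cG\cdot F\leq0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Let $q=1$. By Theorem~\ref{localglobal} it suffices to find a nondegenerate local solution at a given $b\in B$. Embed $\overline K$ in the field of convergent Puiseux series at $b$.

Take a component of $W_{\overline K}$. It lies in a component $\mathcal M$ of the smooth variety of all maps $g:\P^1\to X^\circ_{\overline K}$ with $g^*T_\pi$ ample. Let $d=\dim\mathcal M$. Send a transcendence basis of the function field of $\mathcal M$ to $d$ differentially independent convergent series. This gives a generic point $g$ of $\mathcal M$ with convergent Puiseux coordinates. The curve $g$ is not integral, since its tangent vector at $0$ is general.

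After a base change, $g^*\omega$ therefore defines a foliation as in Lemma~\ref{separatrix}. The lemma gives a point $w(t)$ of $\P^1$ over the formal Puiseux series such that $s=g(w(t))$ is a local solution. The fibers of the evaluation map $\mathcal M\times\P^1\to X^\circ_{\overline K}$ have dimension $d+1-n$. So $g$ has transcendence degree at most $d+1-n$ over $\overline K(s)$. It follows that $s$ has differential transcendence degree at least $n-1=r$.

By Lemma~\ref{generic}, the Zariski closure of $s$ in $X_{\overline K}$ is either the whole variety or a divisor $E$ that is invariant under $\cD$ on $X^\circ$. In the second case $g$ meets $E$ without lying in it, so every curve of $\mathcal M$ has positive intersection with $E$. But an integral curve in $X^\circ$ that meets an invariant subvariety lies in it, and a general member of our component of $W_{\overline K}$ does not lie in $E$. So $s$ is Zariski dense, and it is nondegenerate by Lemma~\ref{generic}.
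\end{proof}

\subsection{The globally generated case}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
We first show that every section $\theta$ of $Q$ on a general fiber $Y$ has a zero. Let $E$ be an elliptic curve with invariant form $dz$. On $Y\times E\to E$ consider the systems $\lambda\,\omega|_Y+\theta\,dz$. For $\lambda\neq0$ they satisfy the hypotheses of case (c), so they have integral sections. By Lemma~\ref{limit} the system with $\lambda=0$ has one too, and $\theta$ vanishes on its image.

The variety of pairs $(\theta,x)\in H^0(X_K,Q)\times X_K$ with $\theta(x)=0$ is a vector bundle over $X_K$, hence irreducible. We have just shown that it dominates $H^0(X_K,Q)$. By generic smoothness, some $\theta\in H^0(X_K,Q)$ vanishes transversally at a point $p\in(X\setminus Z)(\overline K)$.

Let $\kappa$ be a rational $1$-form on $B$ that is regular on $U$ and has poles of high order at all the other points. Put
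$$\omega_\lambda=\omega+\lambda\,\theta\otimes\kappa .$$
These systems all have the same restriction to the general fiber. We claim that for $\lambda\neq0$ the system $\omega_\lambda$ has a nondegenerate local solution at every point. We may shrink $U$, before choosing $\kappa$, so that $\theta$ is regular over it. Corollary~\ref{good} then covers the points of $U$.

At a point outside $U$, regard $p$ as a formal section in a ramified parameter $t$. Complete the components $y$ of $\theta$ to fiber coordinates $(x,y)$ centered at $p$, and divide all these coordinates by a high power of $t$. Then arcs with coordinates in $t\C[[t]]$ are not contained in $Z$. Moreover the coefficients of $\omega$, multiplied by a fixed power of $t$, lie in $\C[[t,x,y]]$. If the pole of $\kappa$ has high enough order, the equation $\omega_\lambda=0$ takes the form
$$y=\lambda^{-1}t^2\,(a_1x'+a_2y'+c),$$
with $a_1$, $a_2$ and $c$ power series in $(t,x,y)$. For every $x\in(t\C[[t]])^r$, the right hand side is a $t$-adic contraction in $y$, so there is a solution. If the components of $x$ are differentially independent, it is nondegenerate by Lemma~\ref{generic}. This proves the claim.

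By Theorem~\ref{localglobal}, $\omega_\lambda$ has an integral section for every $\lambda\neq0$. By Lemma~\ref{limit}, so does $\omega_0=\omega$.
\end{proof}

\section{Two examples}

\subsection{Opers}

Let $Y$ be the variety of Borel subalgebras $\fb\subset\fg$, so that $T_Y=\fg/\fb$. Let $\fb^1$ be the sum of $\fb$ and the negative simple root spaces, and put $Q=\fg/\fb^1$. A connection $d+A$ over $K$ defines a Pfaffian system on $Y\times B$ whose restriction to $T_Y$ is the projection to $Q$. Its integral sections are the Borel reductions in whose frames the connection matrix lies in $\fb^1$. Such a reduction is an {\em oper} if each simple root component of this matrix in $\fb^1/\fb$ is nonzero.

\begin{proof}[Proof of Corollary~\ref{opers}]
Let $f:\P^1\to Y$ be the curve defined by a principal $\mathfrak{sl}_2$. As an $\mathfrak{sl}_2$-module, $\fg=\bigoplus_eH^0(\cO(2e))$, where $e$ runs over the exponents. At $f(w)$, the subspaces $\fb$ and $\fb^1$ meet the summand indexed by $e$ in the sections vanishing at $w$ to order $e$ and $e-1$ respectively. So $D_f$ is the direct sum of the Spencer operators on jet bundles
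$$J^{e-1}\cO(2e)\to J^{e-2}\cO(2e)\otimes\Omega,$$
whose local solutions are the jets of local sections of $\cO(2e)$. These jet bundles are $\cO(e+1)^{e}$ and $\cO(e+2)^{e-1}$. In particular $f^*T_Y$ is ample. On each summand, $D_{f,\alpha}$ maps a space of dimension $e^2$ to one of dimension $e^2-1$.

If $D_{f,\alpha}v=0$, then $w^\alpha v$ is the $(e-1)$-jet of a function $\sum c_kw^{\alpha+k}$. Vanishing of $v$ at $0$ forces $k\geq e$, and vanishing at $\infty$ forces $k\leq e$. So the kernel has dimension at most one, and $f$ is very free.

The global kernel of $D_f$ is $\fg$. Hence the $G$-orbit of $f$ is open in the scheme of integral curves in $Y$, and it gives a component $W$. The points $f(0)$ and $f(\infty)$ are opposite Borel subalgebras. So the fibers of $\ev$ are orbits of maximal tori, and they are irreducible.

Along an oper, the linearization is $v\mapsto dv+[A,v]$ modulo $\fb^1$. A principal nilpotent element of degree $-1$ maps $\fg_{-k}$ onto $\fg_{-k-1}$ for every $k\geq1$. So opers are nondegenerate. By [FZ], every $G$-connection on a formal punctured disc has an oper structure. Theorem~\ref{wa} therefore applies. An integral section that agrees to high order with an oper at one point is itself an oper.
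\end{proof}

Since $Q$ is globally generated here, Theorem~\ref{main}(b) also gives the existence of possibly degenerate opers without using [FZ].

\subsection{Legendrian curves on hypersurfaces}

The fibers in Theorem~\ref{main} can vary in moduli. Let $k$ be odd and $3d\leq2k-5$. We check that a general hypersurface of degree $d$ in $\P^k$, with the restriction of the standard contact form, contains a curve satisfying (\ref{crit}).

Split the coordinates as $(x_0,\dots,x_3;z_1,\dots,z_{k-3})$, orthogonally for the symplectic form. Let $f$ be a Legendrian twisted cubic in $\P^3=\{z=0\}$. Choose forms $g_i(x)$ of degree $d-1$ whose restrictions to $f$ are monomials $w^{e_i}$, where
$$0=e_1\leq\dots\leq e_{k-3}=3d-3,\qquad e_{i+1}-e_i\leq2 .$$
The hypersurface $Y=\{\sum z_ig_i=0\}$ is smooth along $f$, and
$$f^*T_Y=f^*T_{\P^3}\oplus V,\qquad V=\textstyle\bigoplus_i\cO(3-e_{i+1}+e_i).$$
The map in (\ref{crit}) is surjective, with ample kernel $T_{\P^1}\oplus V$. Being unobstructed, $f$ deforms to an integral curve on the general hypersurface, and (\ref{crit}) persists. So Theorem~\ref{main}(a) applies to any one-parameter family of hypersurfaces of degree $d$ that has a general member.

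\end{document}
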